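# The invariant trace formula over a global field of characteristic $p>0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a connected reductive group over a global field of characteristic $p>0$. We establish Arthur's invariant trace formula for $G$, with both sides expanded in local invariant distributions. There is no restriction on $p$. The main tool is an inequality which bounds the truncated kernel by the variation of the test function along polynomial curves. It allows the geometric terms to be integrated against Arthur's singular weights, even when they involve inseparable elements or infinitely many rational orbits. We deduce the simple trace formula for functions that are cuspidal at two places.

## 1. Introduction

### 1.1. The three steps

Let $G$ be a connected reductive group over a global field $F$ of characteristic $p>0$. Over a number field, Arthur reaches the form of the trace formula used in comparisons in three steps:

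- (I) an identity between a coarse geometric expansion and a spectral expansion;
- (II) the fine geometric expansion, in weighted orbital integrals [A85, A86, A88c];
- (III) the conversion of both sides into sums of invariant distributions [A81, A88a, A88b].

For function fields, step (I) is due to Labesse and Lemaire [LL]. Towards (II), Lemaire [Le] splits the unipotent contribution along geometric orbits for every $p$, and leaves its local expansion open. Ladny [Lad] obtains that expansion when $p$ does not divide the order of the absolute Weyl group. Labesse [Lab] treats $\mathrm{SL}_2$ for all $p$. To our knowledge, step (III) has not been carried out for general $G$, even for large $p$.

We carry out (II) and (III) for every $G$ and every $p$.

### 1.2. What replaces the sum over orbits

Arthur's proof of (II) uses the rational Jordan decomposition, the finiteness of the number of local orbits in a geometric class, and the Deligne–Rao measures. The first two fail in small characteristic (see [Le, §1]). We use none of the three.

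Let $S$ be a finite set of places. In place of the finite sum of orbital integrals on a Levi subgroup $M(F_S)$, with coefficients $a^M(S,\gamma)$, we use a single invariant distribution. We prove that it is *tame*, that is, it satisfies an inequality
$$|D(f)|^2\le \mu(|f|)\,\|f\|_d .$$
Here $\|f\|_d$ measures the variation of $f$ along polynomial curves, and $\mu$ is a positive measure with little mass close to, but outside, any invariant subvariety. Tameness passes from $M$ to $G$ under the formation of weighted orbital integrals. This makes an induction on Levi subgroups possible.

### 1.3. The invariant formula

The notation is that of 2.1. In particular $\mathcal L$ is the set of semi-standard Levi subgroups, $c_M^G=|W^M|/|W^G|$, and $S$ is any non-empty finite set containing the ramified places. Let $\mathfrak O^M$ be the set of coarse classes of $M(F)$ defined in [LL, 3.3].

In Part I we construct, by local means, invariant distributions $I_M(D,\cdot)$ and $I_M(\pi,\cdot)$ on $G(F_S)$. They are attached to a tame invariant distribution $D$ supported in $M(F_S)^1$, and to a unitary representation $\pi$ of $M(F_S)$.

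**Theorem 1.3.1.** *For every $f\in C_c^\infty(G(F_S))$,*
$$\sum_{M\in\mathcal L}c_M^G\sum_{\mathfrak o\in\mathfrak O^M}I_M(\mathsf A^M_{\mathfrak o},f)\;=\;\sum_{M\in\mathcal L}c_M^G\int_{\Pi(M,S)}a^M(\pi)\,I_M(\pi,f)\,d\pi .$$
*The global coefficients $\mathsf A^M_{\mathfrak o}$ and $a^M(\pi)d\pi$ are attached to $M$ and do not depend on $G$. Moreover:*

1. *$\mathsf A^M_{\mathfrak o}$ is a tame invariant distribution, supported in the closure of the set of $M(F_S)$-conjugates of $\mathfrak o$. If $\mathfrak o$ meets no proper parabolic $F$-subgroup of $M$, it is the usual elliptic term of $\mathfrak o$.*
2. *The measure $a^M(\pi)d\pi$ is given explicitly by formula (17).*
3. *$I_G(D,f)=D(f)$, and $I_G(\pi,f)$ is the trace in $\pi$ of the restriction of $f$ to $G(F_S)^1$. If $M\ne G$ and $\pi$ is tempered, then $I_M(\pi,f)=0$.*
4. *The left side is a finite sum. The right side is a finite sum of integrals of continuous functions over compact tori.*

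Call $f=\bigotimes_{v\in S} f_v$ *cuspidal at $v$* if $f_v$ has trace zero in every representation of finite length induced from a proper parabolic $F_v$-subgroup.

**Corollary 1.3.2.** *If $f$ is cuspidal at two places, then*
$$\sum_{\mathfrak o\in\mathfrak O^G}\mathsf A^G_{\mathfrak o}(f)=\sum_{\tau}a^G_{\rm disc}(\tau)\,I_G(\tau_S,f),$$
*where the right side is the discrete part of the trace formula (see 7.1).*

As in Arthur's theory, the geometric coefficients are determined by a recursion, and we do not compute them in general. Twisted spaces are not treated.

### 1.4. Earlier ideas used here

The recursions of 4.3 and 6.2 are Arthur's. So are the study of weights through polynomial maps [A88c], the normalization of weighted characters by Plancherel densities [A98], and the proof of Proposition 4.2.1 [A89, §12].

The pairing of parabolic subgroups in 5.3 comes from Chaudouard and Laumon [CL], and is also used in [C] and [Le]. The mean over the truncation parameter in 6.1 is the limit polynomial of [LL, 11.3], in the form given in [Lad]. The new ingredients are the notion of tameness and Theorems 3.2.1 and 5.1.1.

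### 1.5. Organization of the results

Part I is local. It treats tame distributions (section 2), their weighted orbital integrals (section 3), and the invariant distributions (section 4). Part II is global. Section 5 contains the main estimate, and deduces from it Hoffmann's convergence conjecture for all geometric classes. Section 6 gives the geometric expansion. Section 7 gives the spectral expansion and proves the results of 1.3.

# Part I: local distributions

## 2. Tame distributions

### 2.1. Notation and reminders

*§1. Groups and measures.* — Let $\mathbb F_q$ be the field of constants of $F$. We use Arthur's notation. Fix a minimal parabolic subgroup $P_0$ with Levi component $M_0$. We write $\mathcal L(M)$ and $\mathcal F(M)$ for the Levi and parabolic subgroups containing $M$, and $\mathcal P(M)$ for the parabolic subgroups $P=M_PU_P$ with $M_P=M$. Put $\mathcal L=\mathcal L(M_0)$, $\mathcal F=\mathcal F(M_0)$ and $\epsilon_P=(-1)^{\dim\mathfrak a_P^G}$. A superscript $L$ means that $G$ is replaced by the Levi subgroup $L$.

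Fix a compact open subgroup $K=\prod K_v$ of $G(\mathbb A)$, where $K_v$ is special and attached to a point of the apartment of a maximal $F_v$-split torus of $M_0$. Let $S\neq\emptyset$ be a finite set of places outside which $K_v$ is hyperspecial. Put $X_S=X(F_S)$, $\mathcal H(L)=C_c^\infty(L_S)$ and $L_S^1=L_S\cap\ker H_L$. In local formulas $K$ stands for $K_S$.

Haar measures on Levi subgroups and unipotent radicals give volume $1$ to their intersection with $K$. The group $A_M(F)\backslash A_M(\mathbb A)^1$ has volume $1$. The lattice $\mathcal B_M=H_M(A_M(\mathbb A))$ has covolume $1$ in $\mathfrak a_M$, and so does its projection $\mathcal B_M^L$ in $\mathfrak a_M^L$.

*§2. Conjugation.* — Put $f^y(g)=f(ygy^{-1})$ and $f^K=\int_Kf^k\,dk$. For $Q\in\mathcal F$, Arthur's function
$$\Gamma_Q(H,Y)=\sum_{R\supset Q}\epsilon_R\,\tau_Q^R(H)\,\hat\tau_R(H-Y)$$
has bounded support in $H\in\mathfrak a_Q^G$. Put
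$$u_Q(k,y)=\int_{\mathfrak a_Q^G}\Gamma_Q(H,-H_Q(ky))\,dH,\qquad f_Q^k(m)=\delta_Q(m)^{1/2}\int_{U_{Q,S}}f(k^{-1}muk)\,du,$$
$$f_Q=\int_Kf_Q^k\,dk,\qquad f_{Q,y}=\int_Kf_Q^k\,u_Q(k,y)\,dk .$$
Thus $f_{G,y}=f^K$. A family of linear maps $\Phi^L$ on $\mathcal H(L)$, for $L\in\mathcal L(M)$, with values in a fixed vector space, is called *$M$-covariant* if
$$\Phi^L(f^y)=\sum_{Q\in\mathcal F^L(M)}\Phi^{M_Q}(f_{Q,y})\qquad(y\in L_S).\tag{1}$$

The calculus of $(G,M)$-families ([A81, §6], [A82, §7], [A88a, §7]) concerns only root systems, and we use it freely.

*§3. Small values of polynomials.* — Let $B\subset F_v^N$ be compact. There are $C,\varepsilon>0$, depending only on $B$ and $e$, such that every polynomial $g\ne0$ of degree at most $e$ satisfies
$$\operatorname{vol}\{y\in B:\ |g(y)|_v\le\delta\,|g|\}\le C\delta^\varepsilon ,\tag{2}$$
where $|g|$ is the largest absolute value of a coefficient [KT, §2].

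### 2.2. Variation along curves

Let $X$ be a closed $F$-subvariety of an affine space. A *curve of degree $\le d$* is a family $c=(c_v)_{v\in S}$ of $F_v$-morphisms from the affine line to $X$, whose coordinates have degree $\le d$. Give $\mathcal O_S=\prod_{v\in S}\mathcal O_v$ volume $1$, and put $\mathfrak p_S^t=\prod_{v\in S}\mathfrak p_v^t$. For a bounded function $f$ on $X_S$, set
$$\|f\|_d=\|f\|_\infty+\sup_{c,\ t\ge0}\ q^t\sum_{B\in\mathcal O_S/\mathfrak p_S^t}\operatorname{vol}(B)\operatorname{osc}_B(f\circ c).$$
Here $c$ runs over the curves of degree $\le d$, and $\operatorname{osc}_Bg=\sup_{x,y\in B}|g(x)-g(y)|$.

This norm is submultiplicative. Moreover $\|f\circ\psi\|_d\le\|f\|_{de}$ if $\psi$ is a polynomial map over $F_S$ of degree $\le e$.

Call a function *elementary of complexity $\le\kappa$* if it has the form
$$w=\varphi(|g_1|_{v_1},\dots,|g_k|_{v_k}),$$
where $g_i$ is a polynomial over $F_{v_i}$ of degree $\le e$, $ke\le\kappa$, and $\varphi$ is arbitrary.

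**Lemma 2.2.1.** *If such a $w$ is bounded, then $\|w\|_d\le(1+2\kappa d)\|w\|_\infty$.*

*Proof.* Put $v=v_i$. The polynomial $g_i\circ c_v$ is zero or has at most $de$ roots in $\overline F_v$. Its absolute value is constant on every coset of $\mathfrak p_v^t$ whose distance to all roots exceeds $q_v^{-t}$. Each root excludes at most one coset. So $w\circ c$ is constant on each $B$, apart from a set of cosets of total volume at most $kde\,q^{-t}$. ∎

The bound does not depend on the coefficients of the $g_i$. Applying it to polydiscs, we see that every function in $C_c^\infty(X_S)$ has finite norm.

### 2.3. The definition

Suppose that a connected reductive $F$-group $H$ acts on $X$. When $X$ is a reductive group, $H=X$ acts by conjugation unless we say otherwise. For a finite-dimensional $H$-submodule $E\subset F[X]$ with basis $(g_i)$, put $|x|_{E,v}=\max_i|g_i(x_v)|_v$.

For a compact open $\Omega\subset X_S$, let $C^\infty(\Omega)$ be the space of locally constant functions supported in $\Omega$.

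**Definition 2.3.1.** A finite positive measure $\mu$ of compact support on $X_S$ is *thin* if, for every $E$ and every $v\in S$, there are $C,\varepsilon>0$ with
$$\mu\{x:\ 0<|x|_{E,v}\le\delta\}\le C\delta^\varepsilon\qquad(\delta>0).$$
A distribution $D$ on $X_S$ is *tame* if, for every compact open $\Omega$, there are an integer $d$ and a thin measure $\mu$ with
$$|D(f)|^2\le\mu(|f|)\,\|f\|_d\qquad(f\in C^\infty(\Omega)).\tag{3}$$

A thin measure may well give mass to the set $|x|_{E,v}=0$. Tame distributions form a vector space.

**Lemma 2.3.2.**

1. *Thinness is preserved by direct image under an equivariant $F$-morphism, and by multiplication by a non-negative function in $L^2(\mu)$.*
2. *If a measure on $G_S$ is thin for conjugation by a Levi subgroup, its average under conjugation by $K$ is thin for $G$.*
3. *Let $Y$ be an affine space with an action of $H$, and $B\subset Y_S$ a compact open set. If (3) holds, then $D\otimes dy$ satisfies (3) on $\Omega\times B$ for a multiple of $\mu\otimes dy|_B$, and this measure is thin.*

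*Proof.* Submodules pull back to submodules. This and the Cauchy–Schwarz inequality give 1. For 2, observe that $|k^{-1}xk|_{E,v}$ and $|x|_{E,v}$ are comparable, uniformly in $k\in K$, when $E$ is a $G$-module.

The inequality in 3 follows by integrating (3) over $B$. Let $E\subset F[X\times Y]$ be a submodule. The smallest subspace $E'\subset F[X]$ with $E\subset E'\otimes F[Y]$ is also a submodule. If $|x|_{E',v}=0$, then $|(x,y)|_{E,v}=0$ for all $y$. The $x$ with $0<|x|_{E',v}\le\delta^{1/2}$ have measure $O(\delta^{\varepsilon/2})$. For the remaining $x$, apply (2) in the variable $y$. ∎

### 2.4. Multiplication by singular weights

**Proposition 2.4.1.** *Assume (3). For $f\in C^\infty(\Omega)$ and $w\in L^3(\mu)$ elementary, one can define $D(fw)$, bilinearly in $(f,w)$, so that it has its usual meaning when $w$ is locally constant on $\Omega$, and*
$$|D(fw)|^2\le C\,\|f\|_d\ \mu\big(|f|\,(|w|+|w|^3)\big).\tag{4}$$
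*The constant $C$ depends only on $d$ and on the complexity of $w$.*

*Proof.* Write $w=\varphi\circ\mathbf g$ with $\mathbf g=(|g_i|_{v_i})_i$. The set $Z=\mathbf g(\Omega)$ is compact and totally disconnected. For $\psi$ locally constant on $Z$, Lemma 2.2.1 gives
$$|D(f\cdot\psi\circ\mathbf g)|^2\le C\,\|f\|_d\,\|\psi\|_\infty\ \mu(|f|\,|\psi\circ\mathbf g|).$$
Hence $\psi\mapsto D(f\cdot\psi\circ\mathbf g)$ is a complex measure $\rho$ on $Z$, and
$$|\rho|(A)^2\le C\,\|f\|_d\ \mu(|f|\,1_{\mathbf g\in A})$$
for every open and closed $A\subset Z$. By the monotone class theorem, this holds for every Borel set $A$.

Now write $\int|\varphi|\,d|\rho|=\int_0^\infty|\rho|(|\varphi|>s)\,ds$ and apply the Cauchy–Schwarz inequality:
$$\Big(\int|\varphi|\,d|\rho|\Big)^2\le\frac\pi2\,C\,\|f\|_d\int_0^\infty(1+s^2)\,\mu(|f|\,1_{|w|>s})\,ds .$$
So $D(fw):=\int\varphi\,d\rho$ exists and satisfies (4).

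Adding polynomials to the list $\mathbf g$ replaces $\rho$ by a measure whose direct image is $\rho$. The definition is therefore independent of the presentation of $w$, and linear in $w$. If $w$ is locally constant on $\Omega$, then $\varphi$ is locally constant on $Z$, and we recover the usual value. ∎

## 3. Weighted orbital integrals

Fix $M\in\mathcal L$ and $P=MU\in\mathcal P(M)$. Let $v_M(x)$ be the volume of the convex hull in $\mathfrak a_M^G$ of the points $-H_{P'}(x)$, for $P'\in\mathcal P(M)$.

### 3.1. The regular case

Put $\operatorname{dis}(m)=\det(1-\operatorname{Ad}m\,|\,\mathfrak g/\mathfrak m)$, and let $M^{\rm reg}$ be the open set $\operatorname{dis}\ne0$.

The group $U$ has an $M$-stable central filtration whose quotients are $M$-modules. Solving successively on these quotients, we see that the equation $n^{-1}mn=mu$ has a unique solution $n=\nu(m,u)\in U$. The map $\nu:M^{\rm reg}\times U\to U$ is an $M$-equivariant $F$-morphism.

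Let $D$ be an invariant distribution on $M_S$ with support in $M_S^{\rm reg}$. With $D$ acting on the variable $m$, put
$$\begin{aligned}J_M(D,f)&=\int_{M_S\backslash G_S}D\big(|\operatorname{dis}(m)|^{1/2}f(x^{-1}mx)\big)\,v_M(x)\,dx\\&=\int_{U_S}D\big(\delta_P(m)^{1/2}f^K(mu)\,v_M(\nu(m,u))\big)\,du.\end{aligned}\tag{5}$$
The second expression comes from writing $x=nk$ and changing the variable $n$ to $u$. Near the support of $D$, all functions involved are locally constant with compact support.

The family $J_M^L(D,\cdot)$ is $M$-covariant. Indeed, replacing $f$ by $f^y$ replaces $v_M(x)$ by $v_M(xy)$. The product formula for $(G,M)$-families gives
$$v_M(xy)=\sum_{Q\in\mathcal F(M)}v_M^{M_Q}(m_Q)\,u_Q(k_Q,y),$$
where $x\in m_QU_{Q,S}k_Q$ is the Iwasawa decomposition. Integrating the $Q$-term in these coordinates gives (1), as in [A81, Lemma 8.2].

### 3.2. The general case

Let $e_n$ be the Haar probability measure on the $n$-th congruence subgroup of $A_M(\mathcal O_S)$. Let $\chi_\delta$ be the characteristic function of the set of $m\in M_S$ with $|\operatorname{dis}(m)|_v\ge\delta$ for all $v\in S$.

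If $D$ is any invariant distribution on $M_S$, then $D_{n,\delta}=\chi_\delta\cdot(e_n*D)$ is invariant and supported in $M_S^{\rm reg}$.

**Theorem 3.2.1.** *Let $D$ be tame and invariant, $L\in\mathcal L(M)$ and $f\in\mathcal H(L)$. For large $n$ the limit below exists, and there is a polynomial $\Pi$ such that*
$$\lim_{\delta\to0}J_M^L(D_{n,\delta},f)=\Pi(n)+o(1)\qquad(n\to\infty).$$
*Put $J_M^L(D,f)=\Pi(0)$. This number does not depend on the ambient group $G$, and:*

1. *$J_M^L(D,\cdot)$ is a tame distribution on $L_S$;*
2. *the family $J_M^L(D,\cdot)$ is $M$-covariant, and $J_M^M(D,\cdot)=D$;*
3. *$J_M(D,\cdot)$ is supported in the $K$-conjugates of $\operatorname{supp}(D)\,U_S$;*
4. *if $D$ is supported in $M_S^{\rm reg}$, the definition agrees with (5).*

*Proof.* We may take $L=G$, provided we allow $\chi_\delta$ to be defined by a larger group.

*§1. Reduction to a weight.* — Identify $A_M$ with $\mathbb G_m^r$. For $b$ in the affine space $Y$ of dimension $r$, put $a(t,b)=(1+tb_i)_i$. Choose uniformizers $\varpi_v$, and put $a_n(b)=(a(\varpi_v^n,b_v))_{v\in S}$.

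Let $X=M\times U\times Y$, where $M$ acts by conjugation on the first two factors. For $f$ supported in a fixed compact open set, the function
$$h(m,u,b)=\delta_P(m)^{1/2}f^K(mu)\,1_{\mathcal O_S^r}(b)$$
is supported in a fixed compact open product $\tilde\Omega=\Omega_M\times\Omega_U\times\mathcal O_S^r$. By Lemma 2.3.2, the distribution $\tilde D=D\otimes du\otimes db$ satisfies (3) on $\tilde\Omega$, for a thin measure $\tilde\mu=\mu\otimes du\otimes db$.

Put $w_n=v_M(\nu(a_n(b)m,u))$, with $w_n=0$ where $a_n(b)m$ is not regular. For large $n$ we have $h(a_n(b)m,u,b)=h(m,u,b)$, and so
$$J_M(D_{n,\delta},f)=\tilde D\big(h\cdot\chi_\delta(a_n(b)m)\,w_n\big).\tag{6}$$

*§2. The form of the weight.* — Let $P'\in\mathcal P(M)$, and let $\omega$ be a suitable multiple of a $P'$-dominant character of $M$. There is an $F$-representation $V$ of $G$ with a vector $e\in V(F)$ on which $P'$ acts through $\omega$. For the norm defined by a $K_v$-stable lattice,
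$$\langle\omega,H_{P'}(x_v)\rangle=\log\|e\|_v-\log\|x_v^{-1}e\|_v .$$
The weight $v_M(x)$ is a polynomial of degree $\le r$ in finitely many such numbers.

For large $N$, the map $\operatorname{dis}(m)^N\nu(m,u)^{-1}e$ is regular on $M\times U$. In this map, and in $\operatorname{dis}(m)$, replace $m$ by $a(t,b)m$ and clear denominators by a power of $\prod_i(1+tb_i)$. We obtain finitely many polynomial maps over $F$,
$$\Theta(t,x)=\sum_jt^j\,\Theta_j(x)\qquad(x\in X).$$
Each $\Theta_j$ is $M$-equivariant up to a character, so its coordinates span an $M$-submodule of $F[X]$.

Where $a_n(b)m$ is regular, $w_n$ is a fixed polynomial in the numbers $\log\|\Theta(\varpi_v^n,x_v)\|_v$. In particular $w_n$ is elementary on $\tilde\Omega$, with complexity bounded independently of $n$.

The vectors $\nu^{-1}e$ and $e$ have the same component in the $A_M$-weight space of $e$. Hence, on $\tilde\Omega$,
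$$C^{-1}|\operatorname{dis}(a_n(b)m)|_v^N\le\|\Theta(\varpi_v^n,x_v)\|_v\le C.\tag{7}$$

*§3. The limit in $\delta$.* — The Laurent polynomial $a\mapsto\operatorname{dis}(am)$ has $\pm\det(\operatorname{Ad}m\,|\,\mathfrak u)$ as one of its coefficients. After clearing denominators, the polynomial $b\mapsto\operatorname{dis}(a(\varpi_v^n,b)m)$ therefore has a coefficient of absolute value at least $q^{-Cn}$, uniformly for $m\in\Omega_M$.

Apply (2) in the variable $b$. It shows that $a_n(b)m$ is regular $\tilde\mu$-almost everywhere, and the same holds relative to a larger group. Together with (7), it also gives
$$\|w_n\|_{L^s(\tilde\mu)}\le C_s\,n^r\qquad(1\le s<\infty).\tag{8}$$
By (4) and dominated convergence, (6) tends to $\tilde D(hw_n)$ as $\delta\to0$.

*§4. The behaviour in $n$.* — Fix $\Theta$ and $v$. For almost every $x$ there is a least index $j=j(x)$ with $\Theta_j(x_v)\ne0$. By the ultrametric inequality,
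$$\log\|\Theta(\varpi_v^n,x_v)\|_v=\log\|\Theta_j(x_v)\|_v-nj\log q_v,\tag{9}$$
unless $0<\|\Theta_j(x_v)\|_v\le Cq_v^{-n}$. Since $\tilde\mu$ is thin, the exceptional set has measure $O(q^{-\varepsilon n})$. For the same reason, $\log\|\Theta_{j(x)}(x_v)\|_v$ lies in every $L^s(\tilde\mu)$ with $s<\infty$.

Substitute the right sides of (9) in the polynomial that gives $w_n$. We get a finite sum $\sum_kn^kw_{[k]}$, where the $w_{[k]}$ are elementary, independent of $n$, and in every such $L^s(\tilde\mu)$. This sum equals $w_n$ outside a set of measure $O(q^{-\varepsilon n})$.

By (8) and the Cauchy–Schwarz inequality, the difference tends to $0$ in $L^1(\tilde\mu)$ and in $L^3(\tilde\mu)$. Its complexity is bounded, so (4) gives the required asymptotic, with
$$\Pi(n)=\sum_kn^k\,\tilde D(hw_{[k]}).$$

*§5. The properties.* — By (4),
$$|J_M(D,f)|^2\le C\,\|h\|_d\ \mu'(|h|),\qquad \mu'=(|w_{[0]}|+|w_{[0]}|^3)\,\tilde\mu .$$
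We have $\|h\|_d\le C\|f\|_{d'}$ for some $d'$. We also have $\mu'(|h|)\le C\mu''(|f|)$, where $\mu''$ is the $K$-average of the image of $\mu'$ under $(m,u,b)\mapsto mu$. The measure $\mu''$ is thin by Lemma 2.3.2. This proves 1.

Formula (1) holds for each $D_{n,\delta}$, and passes to the limit and to the constant term. For $L=M$ the weight is $1$. This proves 2. Assertions 3 and 4 follow from (5), since $e_n$ concentrates at the identity. ∎

## 4. Weighted characters and invariant distributions

Each $F_v$ is an unramified extension of $\mathbb F_q((t))$. By restriction of scalars, $G_S$ is thus the group of points of a connected reductive group over one local field. Bold letters $\mathbf M,\mathbf L,\mathbf Q$ denote its semi-standard Levi and parabolic subgroups. If $\mathbf M\subset L_S$, then $\mathfrak a_L^*$ embeds diagonally in $\mathfrak a_{\mathbf M}^*$. We write $\operatorname{Av}$ for the mean value of a periodic function.

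### 4.1. Weighted characters

Let $\sigma$ be an irreducible unitary representation of $\mathbf M$. We recall the properties of the standard intertwining operators $M_{\mathbf Q|\mathbf P}(\sigma_\Lambda)$ from [W, IV].

- They are rational, and they factor into rank one operators along minimal galleries.
- If $\mathbf P$ and $\mathbf Q$ are adjacent along the root $\beta$, then $M_{\mathbf P|\mathbf Q}M_{\mathbf Q|\mathbf P}$ is a non-zero scalar function $j_\beta$ of $\Lambda(\beta^\vee)$.
- For imaginary $\Lambda$, the operator $M_{\mathbf P|\mathbf Q}$ is the adjoint of $M_{\mathbf Q|\mathbf P}$.

So $j_\beta\ge0$ on the imaginary axis, and it has a real meromorphic square root along that axis. Put
$$R_{\mathbf Q|\mathbf P}=\prod_\beta j_\beta^{-1/2}\cdot M_{\mathbf Q|\mathbf P},$$
the product being over the walls separating $\mathbf P$ and $\mathbf Q$. The rank one factors are unitary, hence analytic, for imaginary $\Lambda$. We have $R_{\mathbf Q'|\mathbf P}=R_{\mathbf Q'|\mathbf Q}R_{\mathbf Q|\mathbf P}$. Up to sign, these operators are compatible with induction in stages.

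Let $\pi$ be an irreducible unitary representation of $M_S$, and $P\in\mathcal P(M)$. The operators
$$\mathcal R_Q(\Lambda)=R_{Q|P}(\pi)^{-1}R_{Q|P}(\pi_\Lambda)\qquad(Q\in\mathcal P(M),\ \Lambda\in i\mathfrak a_M^*)$$
form a $(G,M)$-family, which does not depend on the choice of square roots. Put
$$\mathcal J_M(\pi,f)=\operatorname{tr}\big(\mathcal R_M\,\operatorname{Ind}_P(\pi,f)\big),\qquad J_M(\pi,X,f)=\operatorname{Av}_{\lambda\in i\mathfrak a_M^*}\ \mathcal J_M(\pi_\lambda,f)\,e^{-\lambda(X)},$$
for $X\in H_M(M_S)$. Put $J_M(\pi,f)=J_M(\pi,0,f)$. These numbers do not depend on $P$, and we extend them additively in $\pi$. The number $J_M(\pi,X,f)$ depends only on the restriction of $f$ to the fibre of $H_G$ over the image of $X$.

The family $\mathcal J_M^L(\pi,\cdot)$ is $M$-covariant, by the computation of [A81, Lemma 8.3], which we recall. By the intertwining property, replacing $f$ by $f^y$ amounts to inserting between the two factors of $\mathcal R_Q(\Lambda)$ the operator
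$$\operatorname{Ind}_Q(\pi,y)\operatorname{Ind}_Q(\pi_\Lambda,y)^{-1}.$$
This operator is multiplication by the function $k\mapsto e^{-\Lambda(H_Q(ky))}$ on $K$. One applies the product formula for $(G,M)$-families, and computes each trace as the integral over $K$ of a kernel. The result is (1).

### 4.2. The maps $\phi_L$

Let $\mathcal I(L)$ be the quotient of $\mathcal H(L)$ by the span of the functions $f^y-f$. We use the trace Paley–Wiener theorem and the spectral density theorem, proved in every characteristic in [HL]. Together they say that traces identify $\mathcal I(L)$ with the space of additive functions $\Phi$ of tempered representations such that:

- (a) for some compact open subgroup $K'$, $\Phi(\pi)=0$ whenever $\pi^{K'}=0$;
- (b) for every $\mathbf M\subset L_S$ and every irreducible tempered representation $\sigma$ of $\mathbf M$, the function $\Lambda\mapsto\Phi(\operatorname{Ind}_{\mathbf M}^{L}\sigma_\Lambda)$ on $i\mathfrak a_{\mathbf M}^*$ is a trigonometric polynomial.

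The space $\mathcal I(L)$ is the direct sum of subspaces $\mathcal I(L)^X$, indexed by the fibres of $H_L$. Let $\mathcal I_{\rm ac}(L)$ be their product.

**Proposition 4.2.1.** *For $f\in\mathcal H(G)$, there is a unique $\phi_L(f)=(\phi_L^X(f))_X\in\mathcal I_{\rm ac}(L)$ such that $\operatorname{tr}\pi(\phi_L^X(f))=J_L(\pi,X,f)$ for all tempered $\pi$. The maps $\phi_L^{L'}$, for $L'\supset L$, form an $L$-covariant family.*

*Proof.* Condition (a) is clear. For (b), the $(G,L)$-family of $\operatorname{Ind}_{\mathbf M}^L\sigma$ is the restriction to $i\mathfrak a_L^*$ of the $(G_S,\mathbf M)$-family of $\sigma$. The descent and splitting formulas [A88a, 7.1 and 7.4] give
$$\mathcal J_L(\operatorname{Ind}_{\mathbf M}^L\sigma_\Lambda,f)=\sum_{\mathbf L\supset\mathbf M}d_{\mathbf M}^G(L,\mathbf L)\ \mathcal J_{\mathbf M}^{\mathbf L}(\sigma_\Lambda,f_{\mathbf Q}).\tag{10}$$
Here $\mathbf Q\in\mathcal P(\mathbf L)$ is selected by a generic vector. The coefficient vanishes unless
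$$\mathfrak a_L^*+\mathfrak a_{\mathbf L}^*=\mathfrak a_{\mathbf M}^*\quad\text{and}\quad\mathfrak a_L^*\cap\mathfrak a_{\mathbf L}^*=\mathfrak a_G^* .\tag{11}$$

Expand the $\mathbf L$-term in a Fourier series in $\Lambda$. A frequency $\mathbf X\in\mathfrak a_{\mathbf M}$ occurs only if its image in $\mathfrak a_{\mathbf L}$ lies in the finite set $H_{\mathbf L}(\operatorname{supp}f_{\mathbf Q})$. Passing to $J_L(\cdot,X,f)$ keeps only the frequencies with image $X$ in $\mathfrak a_L$. By (11) the map $\mathfrak a_{\mathbf M}\to\mathfrak a_L\oplus\mathfrak a_{\mathbf L}$ is injective, so finitely many frequencies remain. This proves (b).

Twisting $\pi$ by $\lambda$ multiplies $J_L(\pi,X,f)$ by $e^{\lambda(X)}$, so the element obtained lies in $\mathcal I(L)^X$. Covariance follows from 4.1. ∎

### 4.3. The invariant distributions

**Lemma 4.3.1.** *Let $(\Phi^L)$ be an $M$-covariant family of distributions. Suppose that, for some $X\in\mathfrak a_M$, each $\Phi^L$ is supported in the fibre of $H_L$ over the image of $X$. Then there are unique invariant distributions $\Psi^L$, with the same support property, such that*
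$$\Phi^{L'}=\sum_{M\subset L\subset L'}\Psi^L\circ\phi_L^{L'}\qquad(L'\in\mathcal L(M)).$$

*Proof.* Since $\phi_G(f)$ is the image of $f$, the formula defines $\Psi^G$ by induction, and the support property is inherited. By covariance,
$$\Psi^G(f^y)=\sum_{Q\in\mathcal F(M)}\Big(\Phi^{M_Q}-\sum_{M\subset L\subset M_Q,\ L\ne G}\Psi^L\circ\phi_L^{M_Q}\Big)(f_{Q,y}).$$
The terms with $Q\ne G$ vanish. The remaining term is $\Psi^G(f^K)$, which does not depend on $y$. ∎

**Definition 4.3.2.** We write $I_M^L(D,\cdot)$ and $I_M^L(\pi,\cdot)$ for the invariant distributions attached by the lemma to $J_M^L(D,\cdot)$ and $J_M^L(\pi,\cdot)$. Here $D$ is tame, invariant and supported in $M_S^1$, and $\pi$ is unitary of finite length.

If $\pi$ is tempered, then $J_M^L(\pi,f)=I_M^M(\pi,\phi_M^L(f))$. By uniqueness, $I_M^L(\pi,\cdot)=0$ for $L\ne M$.

# Part II: the trace formula

We identify $f\in\mathcal H(G)$ with the function $f\otimes1_{K^S}$ on $G(\mathbb A)$. Put $\overline X_G=A_G(\mathbb A)G(F)\backslash G(\mathbb A)$.

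## 5. The main estimate

### 5.1. Statement of the result

Call a subset $\mathfrak o\subset G(F)$ *saturated* if it is stable under conjugation and
$$\mathfrak o\cap P(F)=(\mathfrak o\cap M_P(F))\,U_P(F)\qquad(P\in\mathcal F).$$
The classes in $\mathfrak O^G$ are saturated and partition $G(F)$ [LL, 3.3]. The intersection of a saturated set with a Levi subgroup is saturated in that subgroup, and we still denote it by $\mathfrak o$. Put
$$k_{P,\mathfrak o}(f;x)=\sum_{\gamma\in\mathfrak o\cap M_P(F)}\int_{U_P(\mathbb A)}f(x^{-1}\gamma ux)\,du,$$
$$k^T_{\mathfrak o}(f;x)=\sum_{P\supset P_0}\epsilon_P\sum_{\xi\in P(F)\backslash G(F)}\hat\tau_P(H_P(\xi x)-T)\,k_{P,\mathfrak o}(f;\xi x).$$
In these kernels, and throughout this section, $du$ is the Tamagawa measure.

**Theorem 5.1.1.** *Let $\Omega\subset G_S$ be compact and open. Let $\mathcal T\subset\mathfrak a_{M_0}$ be a compact set of points that are sufficiently regular in terms of $\Omega$. There are an integer $d$ and a thin measure $\mu$ such that*
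$$\Big(\int_{\overline X_G}|k^T_{\mathfrak o}(f;x)|\,dx\Big)^2\le\mu(|f|)\,\|f\|_d$$
*for all $f\in C^\infty(\Omega)$, $T\in\mathcal T$ and saturated $\mathfrak o$. The integral vanishes unless $\mathfrak o$ meets a finite set depending only on $\Omega$ and $\mathcal T$.*

### 5.2. A useful lemma

Fix $v_0\in S$. For $z\in F_{v_0}^\times$, viewed as an idele, let $\Sigma_z$ be the measure on $\mathbb A$ given by
$$\Sigma_z(g)=|z|^{-1}\sum_{\xi\in F}g(z^{-1}\xi).$$

**Lemma 5.2.1.** *Fix a compact set $B\subset\mathbb A$, a compact open subgroup $B^S\subset\mathbb A^S$, and $c_0>0$. There are $C,\eta>0$ such that, whenever $|z|\ge c_0$:*

1. *$\Sigma_z(B)\le C$;*
2. *if $g(x)=f(c(x_S))\,g^S(x^S)$ is supported in $B$, where $c$ is a curve of degree $\le d$ and $g^S$ is $B^S$-invariant with $|g^S|\le1$, then*
$$\Big|\Sigma_z(g)-\int_{\mathbb A}g\Big|\le C\,|z|^{-\eta}\,\|f\|_d .$$

*Proof.* We may assume that $B^S$ is a product of fractional ideals. Put $B_t=\mathfrak p_S^t\times B^S$. By the Riemann–Roch theorem, $\mathbb A=F+zB_t$ as soon as $\operatorname{vol}(zB_t)$ exceeds a constant depending on $F$. Take the largest such integer $t$. It is bounded below, and $q^{-t}\le C|z|^{-\eta}$.

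Every coset of $zB_t$ contains exactly $\operatorname{vol}(zB_t)$ points of $F$. So $\Sigma_z$ and the Haar measure agree on the cosets of $B_t$. This gives 1.

It also bounds the difference in 2 by the sum of $\operatorname{vol}(B')\operatorname{osc}_{B'}g$ over the cosets $B'$ of $B_t$. Cover $B$ by finitely many cosets of $B_0$. If $t\ge0$, the sum is at most $Cq^{-t}\|f\|_d$. If $t<0$, then $|z|$ is bounded and we use 1. ∎

### 5.3. Proof of Theorem 5.1.1

*§1. Reduction theory.* — We begin as in the proof of convergence in [A78, §7] and [LL, 9.1.1], which is recalled in [Le, 4.2]. Arthur's partition gives
$$k^T_{\mathfrak o}(x)=\sum_{P_0\subset Q\subset R}\ \sum_{\xi\in Q(F)\backslash G(F)}F^Q(\xi x,T)\,\sigma_Q^R(H_Q(\xi x)-T)\sum_{Q\subset P\subset R}\epsilon_P\,k_{P,\mathfrak o}(\xi x),$$
where $\sigma_Q^Q=0$ for $Q\neq G$. On the support of $F^Q\sigma_Q^R$, only elements $\gamma\in Q(F)$ contribute to $k_{P,\mathfrak o}$. This requires a regularity condition on $T$ that depends only on $\Omega$. So we may replace $k_{P,\mathfrak o}$ by
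$$k_P^Q(f;x)=\sum_{\gamma\in\mathfrak o\cap M_Q(F)}\ \sum_{\nu\in U_Q^P(F)}\int_{U_P(\mathbb A)}f(x^{-1}\gamma\nu ux)\,du,\qquad U_Q^P=U_Q\cap M_P .$$
These functions are left invariant under $U_R(\mathbb A)$. Put $k_{Q,R}=\sum_{Q\subset P\subset R}\epsilon_Pk_P^Q$.

Use Iwasawa coordinates $x=u'u''amk$, with $u'\in U_R(\mathbb A)$, $u''\in U_Q^R(\mathbb A)$ and $m\in M_Q(\mathbb A)$ in fixed compact sets. We take $a=\zeta(\varpi_{v_0})$, with $\zeta$ in a set of representatives of $X_*(A_Q)/X_*(A_G)$. Let $H$ be the projection of $H_Q(a)$ to $\mathfrak a_Q^G$, and put $\ell(a)=\|H\|$. By [A78, Corollary 6.2], the relevant $a$ satisfy
$$\alpha(H)\ge-C\quad(\alpha\in\Delta_Q^R),\qquad\ell(a)\le C\big(1+\max\nolimits_{\alpha\in\Delta_Q^R}|\alpha(H)|\big).\tag{12}$$
In particular $y=a^{-1}u''a\,mk$ stays in a fixed compact set $\mathcal C\subset G(\mathbb A)$.

We obtain probability measures $\rho_a$ on $\mathcal C$, independent of $f$, $\mathfrak o$ and $T\in\mathcal T$, such that
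$$\int_{\overline X_G}|k^T_{\mathfrak o}|\le C\sum_{Q,R,a}N_a(f),\qquad N_a(f)=\delta_Q(a)^{-1}\int_{\mathcal C}|k_{Q,R}(f;ay)|\,d\rho_a(y).$$

The functions $g\mapsto f(y^{-1}gy)$ are supported in a fixed compact set. Hence $\gamma$ runs over a fixed finite subset of $M_Q(F)$. This proves the last assertion of the theorem.

*§2. Bound by the variation.* — Each group $U_P^{P'}$ with $Q\subset P\subset P'\subset R$ is isomorphic to its Lie algebra as an $F$-variety with an action of $A_Q$ (see [Le, 3.4]). The isomorphism preserves Tamagawa measures, because a nowhere vanishing volume form on an affine space is a constant multiple of the standard one.

Choose coordinates which are eigenvectors, of weights $\beta$. After conjugation by $a^{-1}$ and multiplication by $\prod_\beta|\beta(a)|^{-1}$, the sum over rational points becomes the measure $\bigotimes_\beta\Sigma_{\beta(a)}$. By (12) we have $|\beta(a)|\ge c_0$. So these measures have bounded mass on compact sets.

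Suppose $Q\ne R$, and choose $\alpha\in\Delta_Q^R$ with $\alpha(H)$ maximal. Group the parabolic subgroups between $Q$ and $R$ into pairs $P\subset P'$, with $\Delta_Q^{P'}=\Delta_Q^P\sqcup\{\alpha\}$. Then $\epsilon_P=-\epsilon_{P'}$, and
$$\delta_Q(a)^{-1}(k_{P'}^Q-k_P^Q)(ay)=\sum_\gamma\int f(y^{-1}\gamma u_1u_2u_3y)\ d\Sigma'(u_1)\,\big(d\Sigma''(u_2)-du_2\big)\,du_3 .$$
Here $u_1,u_2,u_3$ run over the adelic points of $U_Q^P$, $U_P^{P'}$, $U_{P'}$, and $\Sigma',\Sigma''$ are the product measures just described. Every weight $\beta$ of $U_P^{P'}$ involves $\alpha$, so $|\beta(a)|\ge C^{-1}e^{\alpha(H)}$.

Replace the factors of $\Sigma''$ by Haar measures, one at a time. At each step, consider the integrand as a function of the coordinate concerned. Its component in $S$ is $f\circ c$, for a curve $c$ of bounded degree $d$. Its component outside $S$ is invariant under a fixed open subgroup, because it is locally constant in all the variables and these stay in a fixed compact set.

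Lemma 5.2.1 therefore applies. With (12), it gives an $\eta'>0$ such that
$$N_a(f)\le C\,e^{-2\eta'\ell(a)}\,\|f\|_d .\tag{13}$$
For $Q=R=G$ there is a single $a$, and (13) is trivial.

*§3. Bound by a thin measure.* — We have $N_a(f)\le\mu_a(|f|)$, where $\mu_a$ is the positive measure on $\Omega$ given by
$$\mu_a(f)=\delta_Q(a)^{-1}\sum_{Q\subset P\subset R}\int_{\mathcal C}k_P^Q(f;ay)\,d\rho_a(y),$$
the kernels being formed with $\mathfrak o=G(F)$. By §2, its mass is bounded independently of $a$.

Let $E\subset F[G]$ be a finite-dimensional submodule, and let $v\in S$. The measure $\mu_a$ is carried by points $y^{-1}m_au\,y$, with $m_a=a^{-1}\gamma\nu a$. The elements $m_a$ lie in a fixed compact subset of $M_P(\mathbb A)$, and their total weight is bounded. The element $u$ is Haar distributed in a fixed compact subset of $U_P(\mathbb A)$. Conjugation by $y$ changes $|\cdot|_{E,v}$ by a bounded factor.

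For $g\in E$, expand $g(mu)$ as a polynomial in $u$. The coefficients span a submodule $E'\subset F[M_P]$. Take a basis of $E'$ consisting of $A_Q$-eigenvectors $g'$.

The adele $g'(m_a)=\chi(a)\,g'(\gamma\nu)$, where $\chi$ is a character of $A_Q$, lies in a fixed compact set. If it is not zero, it is an idele of norm $|\chi(a)|$, by the product formula. Hence
$$g'(m_a)=0\qquad\text{or}\qquad|g'(m_a)|_v\ge C^{-1}e^{-C\ell(a)} .$$

So either $|m_au|_{E,v}=0$ for all $u$, or one of the polynomials $u\mapsto g(m_au)$, with $g$ in the chosen basis of $E$, has a coefficient of at least this order of size. By (2),
$$\mu_a\{0<|x|_{E,v}\le\delta\}\le C\min\big(1,\ \delta e^{C\ell(a)}\big)^{\varepsilon}.$$
This remains true if we decrease $\varepsilon$, so we may assume $C\varepsilon<\eta'$. It follows that the measure $\mu=\sum_{Q,R,a}e^{-\eta'\ell(a)}\mu_a$ is thin.

*§4. Conclusion.* — Take the geometric mean of the two bounds for $N_a(f)$, and apply the Cauchy–Schwarz inequality:
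$$\sum N_a(f)\le C\,\|f\|_d^{1/2}\sum e^{-\eta'\ell(a)}\mu_a(|f|)^{1/2}\le C'\,\|f\|_d^{1/2}\,\mu(|f|)^{1/2}.\qquad∎$$

### 5.4. Application to Hoffmann's kernels

Let $Z\subset G$ be a locally closed $F$-subvariety stable under conjugation, for example the geometric class of a rational element. Define $k^T_{\mathfrak o,Z}$ like $k^T_{\mathfrak o}$, keeping in $k_{P,\mathfrak o}$ only those $\gamma$ for which $Z\cap\gamma U_P$ is dense in $\gamma U_P$.

**Corollary 5.4.1.** *For sufficiently regular $T$, the function $k^T_{\mathfrak o,Z}(f;\cdot)$ is integrable on $\overline X_G$.*

*Proof.* The function $x\mapsto1_Z(x_{v_0})$ is a pointwise limit of locally constant elementary functions $w_j$ of bounded complexity, with $|w_j|\le1$. The set $Z\cap\gamma U_P(F_{v_0})$ has full measure or measure zero, according as $Z\cap\gamma U_P$ is dense or not. Hence $k^T_{\mathfrak o}(fw_j;x)$ tends to $k^T_{\mathfrak o,Z}(f;x)$. Conclude by Theorem 5.1.1, Lemma 2.2.1 and Fatou's lemma. ∎

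This is the function field analogue of Hoffmann's conjecture [Ho], proved over number fields in [FL]. For unipotent $\mathfrak o$ it is the convergence theorem of [Le].

## 6. The geometric expansion

### 6.1. The distribution $J_{\mathfrak o}$ and the action of conjugation

Put $J^T_{\mathfrak o}(f)=\int_{\overline X_G}k^T_{\mathfrak o}(f;x)\,dx$, and
$$\eta_Q(H,Y)=\sum_{Z\in\mathcal B_{M_Q}^G}\Gamma_Q(H+Z,Y).$$
Insert in the kernel the identity $\hat\tau_P(H-Y)=\sum_{Q\supset P}\epsilon_Q\,\hat\tau_P^Q(H)\,\Gamma_Q(H,Y)$. Unfolding as in [A81, §§2–3] and [LL, 11.1–11.2], we get, for $y\in G_S$,
$$J^{T+Y}_{\mathfrak o}(f^y)=\sum_{Q\supset P_0}\int_K\int_{\overline X_{M_Q}}\eta_Q\big(H_Q(m)-T,\ Y-H_Q(ky)\big)\ k^{M_Q,T}_{\mathfrak o}(f_Q^k;m)\,dm\,dk .\tag{14}$$
The right side converges absolutely for sufficiently regular $T$. Hence $J^T_{\mathfrak o}$ converges absolutely for all $T$, and (14) holds for all $T$.

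*§1. Dependence on $T$.* — Let $\mathcal Y\subset\mathcal B_{M_0}$ be a sublattice of finite index whose projection to $\mathfrak a_R^G$ lies in $\mathcal B_{M_Q}^G$ whenever $Q\subset R$. Fix $H$. For $Y\in\mathcal Y$, summing the geometric series over the cones that define $\Gamma_Q$ gives
$$\sum_Z\Gamma_Q(H+Z,Y)\,e^{\lambda(Z)}=\sum_{R\supset Q}g_R(\lambda)\,e^{\lambda(Y_R^G)},$$
with $g_R$ meromorphic and independent of $Y$. Letting $\lambda\to0$, we see that $\eta_Q(H,Y)$ is a polynomial in $Y\in\mathcal Y$, of bounded degree.

By (14), therefore,
$$J^T_{\mathfrak o}(f)=\sum_ib_i(T)\,P_i(T),$$
where the $P_i$ are distinct monomials and the $b_i$ are bounded and $\mathcal Y$-periodic. The same holds if we integrate only over the $x$ with $H_G(x)$ in a given class modulo $\mathcal B_G$. We call $\sum_i\operatorname{Av}(b_i)P_i$ the *polynomial part* of $J^T_{\mathfrak o}(f)$.

Each $s\in W^G$ has representatives $w_s\in G(F)$ and $\tilde w_s\in K$. There is a unique $T_0\in\mathfrak a_{M_0}^G$ with
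$$H_{sP}(w_sx)-T_0=s(H_P(x)-T_0)$$
for all $s$ and all $P\in\mathcal P(M_0)$ [A81, Lemma 1.1]. Define $J_{\mathfrak o}(f)$ as the value at $T_0$ of the polynomial part, and put $J=J_{G(F)}$.

The function $J^T_{\mathfrak o}(f)$ is locally constant outside a locally finite union of hyperplanes. So $\operatorname{Av}(b_i)$ is the limit of the means of $b_i$ over finer and finer lattices. Thus $J(f)$ is the value at $T_0$ of the limit polynomial of [LL, 11.3].

*§2. Properties of $J_{\mathfrak o}$.*

**Proposition 6.1.1.** *The distribution $J_{\mathfrak o}$ is tame, and*
$$J_{\mathfrak o}(f^y)=\sum_{Q\in\mathcal F}c_{M_Q}^G\,J^{M_Q}_{\mathfrak o}(f_{Q,y}).\tag{15}$$

*Proof.* Fix $\Omega$. Lagrange interpolation on the cosets of $\mathcal Y$ gives
$$|J_{\mathfrak o}(f)|\le C\sup_{T\in\mathcal T}|J^T_{\mathfrak o}(f)|$$
for a compact set $\mathcal T$, which we can take as regular as we wish. Tameness follows from Theorem 5.1.1.

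Take $Y=0$ in (14), and split $\overline X_{M_Q}$ according to the class of $H_Q(m)$ modulo $\mathcal B_{M_Q}$. The $Q$-term becomes a finite sum of products of two factors. The first is a periodic function of the component of $T$ in $\mathfrak a_Q$, with mean $u_Q(k,y)$. The second depends only on the component of $T$ in $\mathfrak a_{M_0}^{M_Q}$. Taking polynomial parts at $T_0$ gives
$$J_{\mathfrak o}(f^y)=\sum_{Q\supset P_0}J^{M_Q}_{\mathfrak o}(f_{Q,y}).$$

By the choice of $T_0$, the substitution $x\mapsto w_sx$, for $s\in W^L$, shows that $J^L_{\mathfrak o}$ does not depend on the minimal parabolic subgroup of $L$ used. For any $s\in W^G$, the substitution $x\mapsto w_sx\tilde w_s^{-1}$ gives
$$J^{sL}_{\mathfrak o}(h)=J^L_{\mathfrak o}(h\circ\operatorname{Int}\tilde w_s).$$
Also $f_{sQ,y}\circ\operatorname{Int}\tilde w_s=f_{Q,y}$. Since a standard $Q$ has $1/c_{M_Q}^G$ conjugates in $\mathcal F$, formula (15) follows. ∎

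### 6.2. The coefficients

**Theorem 6.2.1.** *Let $\mathfrak o$ be saturated. There are unique tame invariant distributions $\mathsf A^M_{\mathfrak o}$ on $M_S$, for $M\in\mathcal L$, such that*
$$J^L_{\mathfrak o}=\sum_{M\subset L}c_M^L\,J_M^L(\mathsf A^M_{\mathfrak o},\cdot)\qquad(L\in\mathcal L).$$
*The distribution $\mathsf A^M_{\mathfrak o}$ is supported in $M_S^1$, and in the closure of the set of $M_S$-conjugates of $\mathfrak o\cap M(F)$.*

*Proof.* Assume the result for proper Levi subgroups. We must put
$$\mathsf A^G_{\mathfrak o}=J_{\mathfrak o}-\sum_{M\ne G}c_M^G\,J_M(\mathsf A^M_{\mathfrak o},\cdot).$$
The right side is defined and tame, by Theorem 3.2.1 and Proposition 6.1.1. By (1) and (15),
$$\mathsf A^G_{\mathfrak o}(f^y)=\sum_{Q\in\mathcal F}c_{M_Q}^G\Big(J^{M_Q}_{\mathfrak o}-\sum_{M\subset M_Q,\ M\ne G}c_M^{M_Q}J_M^{M_Q}(\mathsf A^M_{\mathfrak o},\cdot)\Big)(f_{Q,y}).$$
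The terms with $Q\ne G$ vanish by induction. The remaining term is $\mathsf A^G_{\mathfrak o}(f^K)$. So $\mathsf A^G_{\mathfrak o}$ is invariant.

The distribution $J_{\mathfrak o}$ is supported in $G_S^1$, by the product formula. If $\gamma\in\mathfrak o\cap M_P(F)$, then $\gamma U_P(F)\subset\mathfrak o$, and $U_P(F)$ is dense in $U_{P,S}$. So $J_{\mathfrak o}$ is supported in the stated closure. The other terms have the same two properties, by induction and assertion 3 of Theorem 3.2.1. ∎

By the last assertion of Theorem 5.1.1, $J_{\mathfrak o}$ is additive in $\mathfrak o$, with finitely many non-zero terms on each compact set. By induction, the same is true of $\mathsf A^M_{\mathfrak o}$. Thus
$$\mathsf A^M:=\mathsf A^M_{M(F)}=\sum_{\mathfrak o\in\mathfrak O^M}\mathsf A^M_{\mathfrak o}$$
is a locally finite sum.

If $\mathfrak o$ meets no proper parabolic subgroup of $G$, all terms attached to proper subgroups vanish, and
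$$\mathsf A^G_{\mathfrak o}(f)=\int_{\overline X_G}\ \sum_{\gamma\in\mathfrak o}f(x^{-1}\gamma x)\,dx .$$

## 7. The spectral expansion and the invariant formula

### 7.1. The spectral expansion

We start from the final form of the spectral expansion in [LL, 14.4]. It writes $J(f)$ as a sum over $L\in\mathcal L$, with the factor $c_L^G$. The $L$-term is indexed by a Levi subgroup $M_1\subset L$, a representation $\sigma$ in the discrete spectrum of $M_1$, and a regular element $s\in W^L(M_1)$. Its numerical coefficients involve only $L$.

The operator attached to $s$ is induced from an endomorphism of the unitary representation $\operatorname{Ind}_{M_1}^L\sigma$. Decompose this representation and take traces on the multiplicity spaces, as in [A88b, §4]. The theorem of [LL] then reads
$$J(f)=\sum_{L\in\mathcal L}c_L^G\sum_{\tau\in\Pi_{\rm disc}(L)}a^L_{\rm disc}(\tau)\ \operatorname{Av}_{\lambda\in i\mathfrak a_L^*}\operatorname{tr}\big(\mathcal M_L(\tau_\lambda)\operatorname{Ind}_P(\tau_\lambda,f)\big).\tag{16}$$
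The notation is as follows.

- $\Pi_{\rm disc}(L)$ is a set of irreducible unitary representations of $L(\mathbb A)$, finite at each level. We keep only those with a vector fixed by $K^S\cap L(\mathbb A)$.
- The numbers $a^L_{\rm disc}(\tau)$ do not depend on $G$.
- $P\in\mathcal P(L)$, and $\mathcal M_L(\tau_\lambda)$ is attached to the $(G,L)$-family $M_{Q|P}(\tau_\lambda)^{-1}M_{Q|P}(\tau_{\lambda+\Lambda})$ of global intertwining operators.

The term $L=G$ is the *discrete part* of the trace formula.

In their domain of convergence, the global operators are Euler products. On vectors fixed by $K^S$ we therefore have
$$M_{Q|P}(\tau_\lambda)=\prod_\alpha n_\alpha\big(\tau,\lambda(\alpha^\vee)\big)\cdot R_{Q|P}(\tau_{S,\lambda}),$$
where $\alpha$ runs over the reduced roots of $A_L$ that are positive for $Q$ and negative for $P$. The scalar $n_\alpha$ is computed in the Levi subgroup generated by $L$ and the root groups of $\pm\alpha$.

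For imaginary $\lambda$, the global operators are analytic and, up to a constant factor, unitary [MW]. So $n_\alpha$ is analytic and does not vanish there. The functional equation shows that $n_\alpha(\tau,z)\,n_{-\alpha}(\tau,-z)$ is constant.

For $M\supset L$, put
$$r_L^M(\tau_\lambda)=\sum_{B}\operatorname{vol}\big(\mathfrak a_L^M/\mathbb ZB^\vee\big)\prod_{\alpha\in B}\frac{n_\alpha'}{n_\alpha}\big(\tau,\lambda(\alpha^\vee)\big).$$
Here $B$ runs over the bases of $(\mathfrak a_L^M)^*$ formed of reduced roots that are negative for $P$. This function is analytic, periodic, and invariant under $i\mathfrak a_M^*$. It depends neither on $P$ nor on $G$.

By [A81, Corollary 6.5] and [A82, §7], we have $\mathcal M_L=\sum_{M\supset L}r_L^M\,\mathcal R_M$. For an additive function $\Psi$ of unitary representations of $M_S$, define
$$\int_{\Pi(M,S)}a^M(\pi)\Psi(\pi)\,d\pi=\sum_{L\subset M}c_L^M\sum_{\tau\in\Pi_{\rm disc}(L)}a^L_{\rm disc}(\tau)\ \operatorname{Av}_{\lambda\in i\mathfrak a_L^*}\ r_L^M(\tau_\lambda)\,\Psi\big(\operatorname{Ind}_L^M\tau_{S,\lambda}\big).\tag{17}$$

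Since $r_L^M$ is invariant under $i\mathfrak a_M^*$, we may replace $\mathcal J_M(\pi,f)$ by its mean $J_M(\pi,f)$. Formula (16) becomes
$$J(f)=\sum_{M\in\mathcal L}c_M^G\int_{\Pi(M,S)}a^M(\pi)\,J_M(\pi,f)\,d\pi .\tag{18}$$

### 7.2. Proof of Theorem 1.3.1

Fix $h\in\mathcal H(L)$. The number $J_M^L(\pi,h)$ vanishes unless $\pi$ has a vector fixed by a compact open subgroup depending on $h$. It is continuous in $\lambda$ along the families occurring in (17). By induction, $I_M^L(\pi,h)$ has the same two properties.

In the same way, $I_M^L(D,h)$ depends only on the restriction of $D$ to a compact open set determined by $h$. So we can define invariant distributions
$$I^L_{\rm geo}=\sum_{M\subset L}c_M^L\,I_M^L(\mathsf A^M,\cdot),\qquad I^L_{\rm spec}=\sum_{M\subset L}c_M^L\int_{\Pi(M,S)}a^M(\pi)\,I_M^L(\pi,\cdot)\,d\pi ,$$
and they have the finiteness properties stated in assertion 4.

Substitute $J_M=\sum_{L\supset M}I_M^L\circ\phi_L$ in Theorem 6.2.1 and in (18). Since $c_M^G=c_M^Lc_L^G$, we get
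$$\sum_{L\in\mathcal L}c_L^G\,I^L_{\rm geo}(\phi_L(f))=J(f)=\sum_{L\in\mathcal L}c_L^G\,I^L_{\rm spec}(\phi_L(f)).$$
By induction on $\dim G$, the terms with $L\ne G$ are the same on both sides. Hence $I^G_{\rm geo}(f)=I^G_{\rm spec}(f)$, which is the required identity.

Assertions 1, 2 and 3 were obtained in 6.2, 7.1 and 4.3 respectively. ∎

### 7.3. Proof of Corollary 1.3.2

We show that the terms with $M\ne G$ vanish. By induction on the recursion of Lemma 4.3.1, $I_M(D,f)$ is obtained from the numbers $I_M(D_{n,\delta},f)$ by the limiting process of Theorem 3.2.1. So it suffices to prove $I_M(x,f)=0$ when $x$ is either a distribution supported in $M_S^{\rm reg}\cap M_S^1$ or a unitary representation.

Put $\mathbf M=M_S$, and split $x$ according to the fibres of $H_{\mathbf M}$. For a representation $\pi$, this means taking Fourier coefficients in the twists $\pi_\Lambda$, for $\Lambda\in i\mathfrak a_{\mathbf M}^*$. For a given test function, finitely many pieces contribute. For distributions this is clear, and for representations it follows from (10) and (11). We may thus assume that $x$ lies over a single fibre.

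The constructions of 3.1 and of section 4 apply equally to the Levi subgroups $\mathbf L\supset\mathbf M$. They give distributions $J_{\mathbf M}^{\mathbf L}(x,\cdot)$ and $I_{\mathbf M}^{\mathbf L}(x,\cdot)$. Write $f_{\mathbf L}$ for the class of the constant term $f_{\mathbf Q}$. We claim that
$$I_M(x,f)=\sum_{\mathbf L\supset\mathbf M}d_{\mathbf M}^G(M,\mathbf L)\ I_{\mathbf M}^{\mathbf L}(x,f_{\mathbf L}).\tag{19}$$

The argument is that of [A88a, Theorem 8.1]. Denote the right side by $\tilde I_M^G(x,f)$. Fix $\mathbf M\subset\mathbf M_1\subset\mathbf L$. The descent coefficients are transitive [A88a, §7]:
$$\sum_{L\in\mathcal L(M),\ L_S\supset\mathbf M_1}d_{\mathbf M}^L(M,\mathbf M_1)\,d_{\mathbf M_1}^G(L,\mathbf L)=d_{\mathbf M}^G(M,\mathbf L).$$
Only the $L$ with $\mathfrak a_L^*=\mathfrak a_M^*\cap\mathfrak a_{\mathbf M_1}^*$ can contribute. The generic vectors can be chosen compatibly, so that the same $\mathbf Q$ is attached to $\mathbf L$ throughout.

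Formula (10) says that
$$\phi_L(f)_{\mathbf M_1}=\sum_{\mathbf L}d_{\mathbf M_1}^G(L,\mathbf L)\,\phi_{\mathbf M_1}^{\mathbf L}(f_{\mathbf Q}).$$
Therefore
$$\begin{aligned}\sum_{L\supset M}\tilde I_M^L(x,\phi_L(f))&=\sum_{\mathbf L}d_{\mathbf M}^G(M,\mathbf L)\sum_{\mathbf M\subset\mathbf M_1\subset\mathbf L}I_{\mathbf M}^{\mathbf M_1}\big(x,\phi_{\mathbf M_1}^{\mathbf L}(f_{\mathbf Q})\big)\\&=\sum_{\mathbf L}d_{\mathbf M}^G(M,\mathbf L)\,J_{\mathbf M}^{\mathbf L}(x,f_{\mathbf Q})\;=\;J_M(x,f).\end{aligned}$$
The last equality is the descent formula for the $(G,M)$-family defining $J_M(x,f)$. Uniqueness in Lemma 4.3.1 now gives (19).

Suppose that $f$ is cuspidal at $v_1$ and $v_2$. By spectral density, $f_{\mathbf L}=0$ unless $\mathbf L$ contains $G(F_{v_1})\times G(F_{v_2})$. In that case
$$\dim(\mathfrak a_{\mathbf M}^*/\mathfrak a_{\mathbf L}^*)\ge2\dim\mathfrak a_M^G>\dim\mathfrak a_M^G,$$
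so the coefficient in (19) vanishes by (11). Hence $I_M(x,f)=0$.

Only the terms $M=G$ of Theorem 1.3.1 remain. In (17) with $M=G$, the terms $L\ne G$ involve traces of $f$ in properly induced representations, and these vanish. What is left is the discrete part. ∎
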